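\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{The critical temperature of interacting quantum gases\\[3pt]
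\large Upper bounds at all densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove upper bounds on the critical temperature of three-dimensional Bose and
Fermi gases that hold at every density and for arbitrarily strong interactions.
Particles with a hard core of diameter $a$ show no Bose--Einstein condensation,
pair condensation, magnetic order or superfluidity above $T=C/a^2$, whatever
other spin-independent potentials act on them. For the electron gas, the charged
Bose gas and hard spheres at density $\rho$, the same holds above
$T=C\rho^{2/3}$. The constant $C$ is universal. Lennard-Jones fluids obey a
similar bound. All results concern the exact Gibbs state.
\end{abstract}

\tableofcontents

\section{Introduction}

The ideal Bose gas condenses at $T_{\rm fc}=4\pi\zeta(3/2)^{-2/3}\rho^{2/3}$, in
units with $\hbar=2m=k_{\rm B}=1$. At this temperature the thermal wavelength is
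comparable to the distance between the particles. Interactions seem to do little
to raise this scale. Liquid helium becomes superfluid below $T_{\rm fc}$, and in
simulations of hard spheres the critical temperature $T_{\rm c}$ never exceeds
$T_{\rm fc}$ by more than about ten percent \cite{GCL,PGP}. The usual
explanation, developed by Feynman \cite{Fey}, is that quantum order comes from
exchange, and that particles are not exchanged unless their wave packets overlap.
The same reasoning suggests that the Fermi temperature limits superconductivity
and magnetism in the electron gas.

The rigorous bounds on $T_{\rm c}$ for continuum gases rest on a different
quantity, the activity $e^{\mu/T}$. Ginibre's expansions converge when it is
small \cite{Gin}. For bosons with a repulsive potential, Seiringer and Ueltschi
proved exponential decay of the one-particle density matrix when it is less than
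one, and deduced $T_{\rm c}\le T_{\rm fc}(1+C\sqrt{\rho^{1/3}a})$ for a dilute
gas with scattering length $a$ \cite{SU}. Their constant was recently improved in
\cite{NNSS}. In the other direction, condensation at some positive temperature
has now been established for dilute hard spheres \cite{OAI}.

At given $\rho$ and $T$, however, the activity grows without bound as the
repulsion becomes stronger or close packing is approached. Bounds based on it
therefore deteriorate in dense fluids, and they do not cover a one-component
Coulomb gas. Roepstorff's inequality \cite{Roe78} is independent of the
interaction, but it only makes the condensate fraction small at high temperature.
It does not make it vanish. Interaction-independent bounds on $T_{\rm c}$ have
also been sought in the theory of superconductivity \cite{EK,HVR}. In two
dimensions one follows if the universal jump of the superfluid density is taken
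for granted, an argument that is not available in three dimensions.

\medskip

Napi\'orkowski, Reuvers and Solovej \cite{NRS1} studied the phase diagram of the
Bose gas without a diluteness assumption, in a variational model where the free
energy is minimized over quasi-free states. For regular repulsive potentials they
proved that this model has a normal phase at high temperature for every density.
They located its transition in the dilute limit in \cite{NRS2}.

Our aim is to establish the normal phase for the many-body problem itself, in the
range of temperatures that the wave packet argument suggests. We include the
interactions of physical interest that \cite{NRS1} leaves out: hard cores,
Lennard-Jones potentials and Coulomb forces. The proofs do not use positivity of
a path integral, so they apply to fermions as well as to bosons.

\medskip

We consider $N$ identical particles with finitely many spin states on the torus
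$\Lambda=(\R/L\Z)^3$. The Hilbert space $\cH$ consists of the symmetric or the
antisymmetric square-integrable functions of $N$ positions and spins. The
Hamiltonian $H$ is defined by the quadratic form
\begin{equation}\label{eq:form}
\cE(\Psi)=\sum_{j=1}^N\int\big|(-i\nabla_j-A(x_j))\Psi\big|^2
+\int W(x_1,\dots,x_N)|\Psi|^2 .
\end{equation}
Here $A$ is a bounded real vector potential. The function
$W:\Lambda^N\to(-\infty,\infty]$ is measurable, permutation symmetric and bounded
below, and otherwise arbitrary. It may contain external potentials, container
walls and many-body forces of any sign and range.

The form domain consists of those $\Psi\in\cH\cap H^1$ for which \eqref{eq:form}
is finite, and we assume that it is not $\{0\}$. The operator $H$ acts on the
closure of this domain, and $e^{-\beta H}$ is extended by zero to $\cH$. The
Gibbs state at temperature $T=1/\beta$ is
\[
\omega(O)=Z^{-1}\Tr\big(Oe^{-\beta H}\big),\qquad Z=\Tr e^{-\beta H}.
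\]
A constant is called \emph{universal} if it is a pure number. In particular it
does not depend on $N$, $L$, $T$, $A$, $W$, the statistics or the spin. Our
results are stated in the next section.

\section{Main results and sketch of proof}

\subsection{The normal phase}

We always assume that $L\sqrt T\ge10$, and we put
$\lambda=L/\lceil L\sqrt T\rceil$. This is the thermal length $T^{-1/2}$,
adjusted so that it divides $L$. It satisfies $1\le\beta/\lambda^2\le4$. Let
$\cG=(\lambda\Z/L\Z)^3$, and let $Q_z$ be the closed cube of side $\lambda$
centred at $z\in\cG$. We write $B(z,R)$ for an open ball in $\Lambda$, $N(\Omega)$
for the number of particles in $\Omega$, and $N_\sigma(\Omega)$ for the number of
those with spin $\sigma$.

We say that an operator $O$ \emph{carries charge over distance $D$} if there is a
$z\in\cG$ with the following property. For every union of cubes $\Omega$ with
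$Q_z\subset\Omega\subset B(z,D)$, there are $\sigma$ and $q\ne0$ such that
\[
[N_\sigma(\Omega),O]=qO .
\]
The operators that detect off-diagonal long-range order \cite{Yang} and magnetic
order are of this kind. Examples are
\[
a^*(f_1)\cdots a^*(f_n)\,a(g_n)\cdots a(g_1)
\qquad\text{and}\qquad
a^*_\uparrow(f_1)a_\downarrow(f_1)\,a^*_\downarrow(g_1)a_\uparrow(g_1),
\]
where each $f_i$ is supported in one cube and has a definite spin, $f_1$ is
supported in $Q_z$, and the $g_i$ vanish on $B(z,D)$. For fermions these
operators are bounded. For bosons they become bounded uniformly in $N$ after a
cut-off on the local particle number, which does not affect the commutation
relation.

\begin{definition}
The system is \emph{normal with constant $K$} if, provided that $L\ge K\lambda$,
the following two statements hold.
\begin{enumerate}
\item Every bounded operator $O$ that carries charge over distance $D$ satisfies
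\begin{equation}\label{eq:decay}
|\omega(O)|\le K\|O\|\,e^{-D/\lambda}.
\end{equation}
\item Let $Z_k$ be the partition function with $A$ replaced by $A+k$. For every
constant vector $k\in\R^3$,
\begin{equation}\label{eq:twist}
|\ln Z_k-\ln Z|\le Ke^{-L/\lambda}.
\end{equation}
\end{enumerate}
\end{definition}

The first statement excludes condensation of particles, pairs or larger clusters.
Since $H$ is invariant under spin rotations, it also excludes ferromagnetic and
antiferromagnetic order. The second says that the free energy is insensitive to a
twist of the boundary conditions. The superfluid density \cite{FBJ} therefore
vanishes in the thermodynamic limit.

\subsection{Bounds on the critical temperature}

Our first result makes no assumption on the interaction other than the presence
of a hard core.

\begin{theorem}[Hard cores with arbitrary interactions]\label{thm:core}
There are universal constants $C$ and $K$ with the following property. Suppose
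that $W=+\infty$ whenever two particles are at distance less than $a$. If
\[
T\ge C/a^2,
\]
then the system is normal with constant $K$.
\end{theorem}

There is no restriction on the density, the magnetic field, or the strength and
range of the remaining forces. As the constants do not depend on $N$, the
conclusion also holds in the grand canonical ensemble, at every chemical
potential for which it is defined.

Next we turn to Coulomb forces. Let $G$ be the periodic Coulomb potential, given
by $-\Delta G=4\pi(\delta-L^{-3})$ and $\int G=0$. Particles of charge $e>0$ in a
background of opposite sign with density $n_{\rm b}$ have the potential energy
\begin{equation}\label{eq:jellium}
W=e^2\sum_{i<j}G(x_i-x_j)-e^2\sum_j(G*n_{\rm b})(x_j).
\end{equation}
For constant $n_{\rm b}$ this is the electron gas or the charged Bose gas,
according to the statistics. A periodic or random $n_{\rm b}$ models a solid with
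fixed, smeared nuclei.

\begin{theorem}[Coulomb gases]\label{thm:coulomb}
There are universal constants $C$ and $K$ with the following property. Let $A=0$
and let $W$ be given by \eqref{eq:jellium}. Suppose that $N/L^3\le\rho$, that
$0\le n_{\rm b}\le\rho$, and that $L\ge\max\{\rho^{-1/3},(T/e^2\rho)^{1/2}\}$. If
\[
T\ge C\rho^{2/3},
\]
then the system is normal with constant $K$.
\end{theorem}

The bound does not involve $e$. The electron gas is thus neither superconducting
nor magnetic above a fixed multiple of its Fermi temperature, from the weakly
coupled plasma to the regime of the Wigner crystal. To our knowledge, the absence
of such order had not been proved for this model at any temperature.

For short-range forces we take $A=0$, $\rho=N/L^3$ and
$W=\sum_{i<j}\sum_{n\in\Z^3}V(x_i-x_j+nL)$, with an even measurable function $V$.
We say that $V$ is of \emph{Lennard-Jones type} if $V=V_0+V_1$, where for some
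$s>3$ and $\kappa>0$
\begin{equation}\label{eq:LJ}
\kappa^{-1}|x|^{-s}\one(|x|\le\kappa^{-1})\le V_0(x)\le\kappa|x|^{-s},
\qquad |V_1(x)|\le\kappa(1+|x|)^{-4}.
\end{equation}
The $12$--$6$ potential commonly used for helium is an example.

\begin{theorem}[Short-range forces]\label{thm:short}
The system is normal with constant $K$ in each of the following cases.
\begin{enumerate}
\item $V$ is the hard-sphere potential of any diameter $a>0$, and
$T\ge C\rho^{2/3}$.
\item $V\ge0$ is bounded, integrable and bounded away from zero near the origin,
and $T\ge C\rho^{2/3}+\rho\int V$.
\item $V$ is of Lennard-Jones type, and $T\ge C(1+\rho^{2/3})$.
\end{enumerate}
The constants $C$ and $K$ are universal in the first two cases. In the third they
depend only on $s$ and $\kappa$.
\end{theorem}

The second case contains the potentials of \cite{NRS1}. It is the many-body
version of the high-temperature part of their theorem on the canonical phase
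transition. For bosons it is close to what \cite{SU} gives in the grand canonical
ensemble.

\begin{corollary}[Absence of Bose--Einstein condensation]\label{cor:bec}
Under the assumptions of Theorem \ref{thm:core}, \ref{thm:coulomb} or
\ref{thm:short}, and for $L\ge K\lambda$, the one-particle density matrix
$\gamma$ satisfies
\[
\|\one_{Q_z}\gamma\one_{Q_{z'}}\|\le K'e^{-|z-z'|/(2\lambda)},
\]
where $K'$ is independent of $N$ and $L$ for fixed $T$, $\rho$ and interaction
parameters. In particular, the largest eigenvalue of $\gamma$ stays bounded in
the thermodynamic limit.
\end{corollary}

\subsection{A general criterion}

All three theorems follow from a criterion that involves only the mean density.
It asks that the gas remain far from degenerate in every external potential of
order $T$.

\begin{theorem}[Criterion for the normal phase]\label{thm:criterion}
Let $h_0=3\cdot10^5$. There are universal constants $c_0\in(0,1]$ and $C$ with
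the following property. Let $R\ge\lambda$. Suppose that for every constant
$k\in\R^3$ and every measurable $v$ with $0\le v\le h_0T$, the Gibbs state
$\av{\cdot}$ of $H-\sum_jv(x_j)$ with vector potential $A+k$ satisfies
\begin{equation}\label{eq:criterion}
\av{N(B(z,R))}\le c_0R/\lambda\qquad\text{for all }z\in\Lambda .
\end{equation}
Then the system is normal with constant $Ce^{R/\lambda}$.
\end{theorem}

It takes about $R/\lambda$ overlapping wave packets to cross a ball of radius
$R$. Condition \eqref{eq:criterion} says that, on average, there are too few.

\subsection{The phase diagram}

Let $T_{\rm c}(\rho)$ be the infimum of the temperatures above which the gas is
normal in the thermodynamic limit. Our results confine all ordered phases of the
kinds listed above to the region $T\le C\rho^{2/3}$ for Coulomb gases and hard
spheres, and to $T\le C/a^2$ for any system with a hard core.

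The form of Theorem \ref{thm:core} is optimal. By \cite{OAI}, bosonic hard
spheres at a sufficiently small value of $\rho a^3$ condense at some positive
temperature, and by scaling this temperature is a constant times $a^{-2}$. The
supremum of $a^2T_{\rm c}$ over all densities and all interactions with a hard
core is therefore a finite positive number. No bound in terms of $\rho$ alone can
hold for arbitrary $W$, since a potential can compress a gas into a small
fraction of $\Lambda$.

\begin{remark}
Our constants are very large, and we have not tried to reduce them. The results
say nothing about the small shift of $T_{\rm c}$ in the dilute limit. We also do
not treat Coulomb matter with point nuclei, for which \eqref{eq:criterion}
remains to be verified.
\end{remark}

\subsection{Sketch of proofs and set-up of the paper}

Section \ref{sec:prelim} collects two operator inequalities.

Theorems \ref{thm:criterion} and \ref{thm:core} are proved in Section
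\ref{sec:normal}. We expand $e^{-\beta H}$ by turning cubes into impenetrable
walls. The interaction across a wall is left untouched. A closed wall still
conserves the number of particles inside it, so only long chains of cubes
contribute to \eqref{eq:decay}. Expansions in Dirichlet conditions go back to
Glimm, Jaffe and Spencer \cite{GJS}, and the resummation is similar to the one
used for lattice systems in \cite{Has,Kli}.

The difficulty is to bound the resulting alternating sums without any information
on $W$. We write each sum as one matrix element of a semigroup on a larger space,
and conjugate this semigroup with an exponential weight. Scalar weights of this
type are due to Davies \cite{Dav}; see \cite{KT} for their use in quantum lattice
systems. Our weight is a matrix that mixes the copies with and without a wall. It
commutes with $W$, and this is the reason why the bounds are universal.

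In Section \ref{sec:density} we verify \eqref{eq:criterion} for Theorems
\ref{thm:coulomb} and \ref{thm:short}. We move one particle and apply the
energy--entropy inequality \cite{Roe76,FV}. For Coulomb forces the displacement
must be isotropic, so that Newton's theorem controls the field of distant
charges. Such isotropic averaging was used for classical Coulomb gases by Thoma
\cite{Tho}. A quantum particle must also land in an empty region, or exchange
terms appear. We meet both requirements by letting it perform an isotropic random
walk until it finds a vacancy. The walk is long only in crowded regions, and
there each step gains more Coulomb energy than it costs.

\section{Preliminaries}\label{sec:prelim}

From now on $C$ and $c$ denote positive constants that may change from line to
line. They are universal unless stated otherwise. For a function $f$ on
$\Lambda^N$ we write $|\nabla f|^2=\sum_j|\nabla_jf|^2$. If $f$ is real and
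Lipschitz, then expanding the gradients gives
\begin{equation}\label{eq:ims}
\Re\cE(f^2\Psi,\Psi)=\cE(f\Psi)-\int|\nabla f|^2|\Psi|^2 .
\end{equation}
Here $f$ need not be symmetric, if $\cE$ is read as a form on functions without
symmetry. An eigenfunction $\Psi\in\cH$ of $H$ with eigenvalue $E$ is also an
eigenfunction for that form, because the form commutes with permutations. In this
case the left side of \eqref{eq:ims} equals $E\|f\Psi\|^2$.

\begin{lemma}[Trace norm of a weighted semigroup]\label{lem:trace}
Let $\bH$ be self-adjoint and bounded below, with compact resolvent. Let $U(t)$,
$0\le t\le\beta$, be a norm-$C^1$ family of bounded invertible operators, and let
$E_1\le E_2\le\dots$ be real numbers. Suppose that, for all $t$ and $n$,
\begin{equation}\label{eq:kyfan}
\sum_{i=1}^n\Re\big\langle U(t)\psi_i,\big(U(t)\bH-\dot U(t)\big)\psi_i\big\rangle
\ge\sum_{i=1}^nE_i
\end{equation}
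whenever the $\psi_i$ are in the domain of $\bH$ and the $U(t)\psi_i$ are
orthonormal. Then
\[
\big\|U(\beta)e^{-\beta\bH}U(0)^{-1}\big\|_1\le\sum_ie^{-\beta E_i}.
\]
\end{lemma}

\begin{proof}
Take orthonormal vectors $\phi_1,\dots,\phi_n$, and let $d(t)>0$ be the Gram
determinant of $\phi_i(t)=U(t)e^{-t\bH}U(0)^{-1}\phi_i$. It is continuous, and
differentiable for $t>0$. A time-independent change of basis multiplies $d$ by a
constant. To compute $(\ln d)'$ at a given time, we may therefore assume that the
$\phi_i(t)$ are orthonormal at that time. Then
\[
(\ln d)'=\sum_{i\le n}\frac{d}{dt}\|\phi_i(t)\|^2\le-2\sum_{i\le n}E_i .
\]
We integrate and maximize over the $\phi_i$. This shows that the singular values
$s_1\ge s_2\ge\dots$ of $U(\beta)e^{-\beta\bH}U(0)^{-1}$ satisfy
$\prod_{i\le n}s_i\le\prod_{i\le n}e^{-\beta E_i}$ for every $n$. By Weyl's lemma
on majorization \cite[Chapter 1]{Sim}, these inequalities for the products imply
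the same inequalities for the sums.
\end{proof}

The next lemma is a form of the energy--entropy inequality \cite{Roe76,FV}.

\begin{lemma}[Energy--entropy inequality]\label{lem:eeb}
Let $\Psi_n$ be an orthonormal eigenbasis of $H$, with eigenvalues $E_n$ and
Gibbs weights $p_n$. Let $O$ be a bounded operator that maps the form domain into
itself. Then, for every $\theta>0$,
\[
(\ln\theta)\,\omega(O^*O)-\theta\,\omega(OO^*)
\le\beta\sum_np_n\Big(\cE(O\Psi_n)-E_n\|O\Psi_n\|^2\Big).
\]
\end{lemma}

\begin{proof}
The right side equals
$\sum_{m,n}p_n\ln(p_n/p_m)\,|\langle\Psi_m,O\Psi_n\rangle|^2$. The negative terms
of this series are summable, since the mean energy is finite. Now use
$p\ln(p/p')\ge p\ln\theta-\theta p'$.
\end{proof}

Two distinct sites of $\cG$ are called adjacent if their cubes intersect, so each
site has $26$ neighbours. For $S\subset\cG$, let $\partial S$ be the set of sites
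outside $S$ that are adjacent to $S$. We put $Q_S=\bigcup_{z\in S}Q_z$ and
$Q^*_S=\bigcup_{z\in S}Q_z^*$, where $Q^*_z$ is the open cube of side $3\lambda$
centred at $z$. At most $(26e)^n\le71^n$ connected sets of $n$ sites contain a
given site. Since $71\cdot4e^{-9}<e^{-3}$, we have
\begin{equation}\label{eq:animals}
\sum_{\substack{S\ni z\text{ connected}\\ |S|\ge n}}(4e^{-9})^{|S|}\le Ce^{-3n}.
\end{equation}

\section{The normal phase}\label{sec:normal}

\subsection{Expansion in walls}

For $E\subset\cG$, let $H_E$ be the Hamiltonian obtained by setting $W=+\infty$
whenever a particle is in $Q_E$. Let $\cT_E=e^{-\beta H_E}$, extended by zero as
before. For disjoint $S,E\subset\cG$ we define
\[
\cT[S,E]=\sum_{F\subset S}(-1)^{|F|}\,\cT_{E\cup F}.
\]
In a path integral this would be the weight of the paths that visit every cube of
$S$ and no cube of $E$. We have $\cT[\emptyset,\emptyset]=e^{-\beta H}$, and for
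$z\notin S\cup E$
\begin{equation}\label{eq:split}
\cT[S,E]=\cT[S\cup\{z\},E]+\cT[S,E\cup\{z\}].
\end{equation}
We call a connected set \emph{large} if it has at least $L/(2\lambda)$ sites.

\begin{lemma}[Effect of walls]\label{lem:walls}
Let $S,E\subset\cG$.
\begin{enumerate}
\item If $\partial S\subset E$, then $\cT_E$ commutes with $N_\sigma(Q_S)$.
\item If $\cG\setminus E$ has no large connected component, then $\Tr\cT_E$ does
not change when a constant vector $k$ is added to $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
A function in the form domain of $H_E$ vanishes almost everywhere on the
configurations with a particle in $Q_E$, and so does its gradient.

For the first statement, choose a Lipschitz function $\eta$ that equals $1$ on
$Q_S$ and $0$ outside $Q_{S\cup\partial S}$. On the form domain,
$\exp(i\alpha N_\sigma(Q_S))$ acts as multiplication by
$\exp(i\alpha\sum_j\eta(x_j)\delta_{\sigma_j\sigma})$. The gradient of this
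multiplier vanishes unless a particle is in $Q_E$. It therefore preserves the
form, for every real $\alpha$.

For the second statement, note that the cubes of each component of
$\cG\setminus E$ lie in a box of side less than $L/2$. Different components are
at positive distance from each other. Hence there is a Lipschitz function $\eta$
on $\Lambda$ with $\nabla\eta=k$ almost everywhere outside $Q_E$. The unitary
$\exp(i\sum_j\eta(x_j))$ intertwines the two forms.
\end{proof}

\subsection{A bound that is independent of the interaction}

The following estimate is the main step in the proof of Theorem
\ref{thm:criterion}.

\begin{proposition}\label{prop:key}
For all $A$ and $W$, and all disjoint $S,E\subset\cG$,
\[
\|\cT[S,E]\|_1\le(4e^{-10})^{|S|}\,\Tr\exp\big(-\beta H+h_0N(Q_S^*)\big).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: one semigroup for all terms.} We work on
$\cH\otimes(\mathbb C^2)^{\otimes S}$. The standard basis of the second factor is
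labelled by the subsets $F\subset S$, where $z\in F$ stands for the second basis
vector at $z$. Let
\[
\bH=\bigoplus_{F\subset S}H_{E\cup F},
\]
acting on the closure $\cK$ of its form domain. Its form is the restriction of
$\cE\otimes1$ to the vectors $(\Psi_F)$ for which $\Psi_F$ vanishes whenever a
particle is in $Q_{E\cup F}$. With $\xi_\pm=\bigotimes_{z\in S}(1,\pm1)$, we have
\begin{equation}\label{eq:element}
\cT[S,E]=\langle\xi_+|\,e^{-\beta\bH}\,|\xi_-\rangle ,
\end{equation}
where the matrix element is taken in the second factor. Let $\Sigma_z$ be the
matrix that exchanges the two basis vectors at $z$. Then
$\Sigma_z\xi_\pm=\pm\xi_\pm$.

\emph{Step 2: the weight.} For $z\in S$, define
\[
\chi_z(x_1,\dots,x_N)=\max_j\ \min\Big\{1,\Big(\frac32-\frac{|x_j-z|_\infty}{\lambda}\Big)_+\Big\}.
\]
This function equals $1$ if $Q_z$ is occupied and $0$ if $Q_z^*$ is empty. It
satisfies $|\nabla_j\chi_z|\le\lambda^{-1}\one(x_j\in Q^*_z)$ almost everywhere.
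We put $U(t)=e^{\Phi(t)}$, where
\[
\Phi(t)=5\sum_{z\in S}\Big[(1-\chi_z)\Sigma_z+\Big(\frac{2t}\beta-1\Big)\chi_z\Big].
\]
At a given configuration, $U(t)^{\pm1}$ mixes $F$ with $F\triangle\{z\}$ only if
$Q_z$ is empty. There the wall at $z$ imposes no condition. Hence $U(t)^{\pm1}$
preserves the form domain of $\bH$. Being self-adjoint, it preserves both $\cK$
and $\cK^\perp$.

The functions $\chi_z$ drop out at the two ends of the time interval:
\begin{equation}\label{eq:ends}
U(\beta)\xi_+=e^{5|S|}\xi_+,\qquad U(0)^{-1}\xi_-=e^{5|S|}\xi_- .
\end{equation}

\emph{Step 3: the cost of the weight.} In the joint eigenbasis of the $\Sigma_z$,
the weight is a real scalar function on each component, and the form
$\cE\otimes1$ is unchanged. So \eqref{eq:ims} applies. For $\psi$ in the domain
of $\bH$ and $\phi=U(t)\psi$, it gives
\[
\Re\big\langle U\psi,(U\bH-\dot U)\psi\big\rangle
=(\cE\otimes1)(\phi)-\big\langle\phi,(|\nabla\Phi|^2+\dot\Phi)\phi\big\rangle .
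\]
Each point lies in at most $27$ of the cubes $Q_z^*$. Therefore
\[
|\nabla_j\Phi|\le\frac{270}\lambda\,\one(x_j\in Q_S^*),\qquad
\beta\dot\Phi\le270\,N(Q_S^*).
\]
As $\beta\le4\lambda^2$, we obtain
$\beta(|\nabla\Phi|^2+\dot\Phi)\le h_0N(Q_S^*)$. By the min-max principle,
\eqref{eq:kyfan} holds with the eigenvalues of $(H-h_0TN(Q_S^*))\otimes1$. Lemma
\ref{lem:trace} now yields
\[
\big\|U(\beta)e^{-\beta\bH}U(0)^{-1}\big\|_1
\le2^{|S|}\,\Tr\exp\big(-\beta H+h_0N(Q^*_S)\big).
\]
By \eqref{eq:element} and \eqref{eq:ends}, the matrix element of the operator on
the left between $\xi_+$ and $\xi_-$ is $e^{10|S|}\cT[S,E]$. Since
$\|\xi_+\|\,\|\xi_-\|=2^{|S|}$, the claim follows.
\end{proof}

\subsection{Proof of the criterion}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
\emph{Step 1: use of the density bound.} A connected set of $n$ sites can be
traversed by a walk of at most $2n$ steps between adjacent sites. Cut this walk
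into pieces of $\lceil R/\lambda\rceil$ steps. It follows that, if $S$ has
$\nu(S)$ components, then $Q^*_S$ is covered by $C(\nu(S)+|S|\lambda/R)$ balls of
radius $R$.

Let $\av{\cdot}_t$ be the Gibbs state with $v=th_0T\one_{Q_S^*}$. By
\eqref{eq:criterion},
\[
\ln\frac{\Tr\exp(-\beta H+h_0N(Q_S^*))}{Z}=h_0\int_0^1\av{N(Q_S^*)}_t\,dt
\le Ch_0c_0\Big(\nu(S)\frac R\lambda+|S|\Big).
\]
We fix $c_0\le1$ such that $Ch_0c_0\le1$. Then
\begin{equation}\label{eq:tilt}
\Tr\exp\big(-\beta H+h_0N(Q_S^*)\big)\le e^{\nu(S)R/\lambda+|S|}\,Z .
\end{equation}
The same holds with $A+k$ and $Z_k$ in place of $A$ and $Z$.

\emph{Step 2: decay of correlations.} Let $O$ carry charge over distance $D$, and
let $z$ be the site in the definition. Starting from $\cT[\emptyset,\emptyset]$,
we apply \eqref{eq:split} repeatedly. Each time we choose an undecided site other
than $z$ that is adjacent to $z$ or to a site in the first argument. When no such
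site is left, we have
\[
e^{-\beta H}=\sum_{S\ni z\text{ connected}}\cT[S\setminus\{z\},\partial S].
\]
By Lemma \ref{lem:walls}, the term belonging to $S$ commutes with every
$N_\sigma(Q_S)$. If $Q_S\subset B(z,D)$, then $qO=[N_\sigma(Q_S),O]$ for some
$q\ne0$, so the trace of $O$ against this term is zero. For all other $S$ we have
$\sqrt3\lambda|S|\ge D$. Proposition \ref{prop:key}, \eqref{eq:tilt} and
\eqref{eq:animals} give
\[
|\omega(O)|\le Ce^{R/\lambda}\|O\|
\sum_{\substack{S\ni z\text{ connected}\\|S|\ge D/(\sqrt3\lambda)}}(4e^{-9})^{|S|}
\le Ce^{R/\lambda}\|O\|\,e^{-D/\lambda}.
\]

\emph{Step 3: twisted boundary conditions.} Applying \eqref{eq:split} at every
site gives $e^{-\beta H}=\sum_{P\subset\cG}\cT[P,\cG\setminus P]$. Let $Z^\flat$
be the trace of the part of this sum in which $P$ has no large component. By
Lemma \ref{lem:walls}, $Z^\flat$ is the same for $A$ and for $A+k$.

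We use inclusion--exclusion over the large components of $P$, and then resum the
remaining sites by \eqref{eq:split}. The result is
\[
Z-Z^\flat=\sum_{n\ge1}(-1)^{n+1}\sum_{\{S_1,\dots,S_n\}}\Tr\cT[S,\partial S],
\qquad S=S_1\cup\dots\cup S_n .
\]
The inner sum runs over families of large connected sets that are pairwise
disjoint and non-adjacent. Proposition \ref{prop:key} and \eqref{eq:tilt} imply
that $|Z-Z^\flat|\le(e^\eta-1)Z$, where
\[
\eta=e^{R/\lambda}\sum_{S\text{ large, connected}}(4e^{-9})^{|S|}
\le Ce^{R/\lambda}(L/\lambda)^3e^{-3L/(2\lambda)}\le Ce^{R/\lambda}e^{-L/\lambda}.
\]
Likewise $|Z_k-Z^\flat|\le(e^\eta-1)Z_k$. If $L\ge K\lambda$, with
$K=Ce^{R/\lambda}$ and $C$ large enough, then $\eta\le1/10$. Hence
$|\ln Z_k-\ln Z|\le4\eta$, which proves \eqref{eq:twist}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:core}]
Take $R=\lambda/c_0$. If $T\ge4/(c_0a)^2$, then $R\le a/2$, so a ball of radius
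$R$ contains at most one particle. Thus \eqref{eq:criterion} holds for all $v$
and $k$.
\end{proof}

\section{Bounds on the density}\label{sec:density}

Throughout this section $A$ is a constant vector, and $\av{\cdot}$ is the Gibbs
state of $H-\sum_jv(x_j)$ for an arbitrary measurable $v$ with $0\le v\le h_0T$.
All bounds are uniform in $A$ and $v$. We write $X=(x_1,\dots,x_N)$, and $X_j$
for $X$ with $x_j$ omitted. The letter $Y$ denotes a configuration of $N-1$
particles.

\subsection{Moving a particle to a vacancy}

We fix a length $\ell\ge\lambda$ such that $\rho\ell^3\le c_1$, where
$\rho\ge N/L^3$ and $c_1$ is a small universal constant. Then $L\ge10\ell$, and
for every $Y$ at least half of $\Lambda$ is at distance $4\ell$ or more from $Y$.

We write $W(x,Y)=W_0(Y)+\varphi(x,Y)$, where $\varphi$ is the potential felt by
the particle at $x$. We assume that $W_0$ and $\varphi$ are bounded below, and
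that $\varphi$ is bounded on $\{\dist(x,Y)\ge\ell\}$. No constant will depend on
these bounds.

Let $J$ be an even probability density on $\Lambda$ with $\inf J>0$, such that
\begin{equation}\label{eq:J}
J*J\le C_1J,\qquad J(x)\le C_1J(x')\quad\text{for }|x-x'|\le10\ell .
\end{equation}
In both of our applications $C_1$ is universal. We introduce the functions
\[
g(x)=\min\{1,(2-|x|/\ell)_+\},\qquad
\vartheta(y,Y)=\frac\pi2\min\{1,(4-\dist(y,Y)/\ell)_+\},
\]
and three ways of counting the particles near a point $z\in\Lambda$:
\[
M_z=\sum_jg(x_j-z)^2,\qquad N_z=N(B(z,2\ell)),\qquad\varrho_z=\sum_jJ(x_j-z).
\]
When they are evaluated on $Y$, the sums have $N-1$ terms. A covering argument
gives
\begin{equation}\label{eq:cover}
N(B(z,\ell))\le M_z\le N_z,\qquad\av{N_z}\le C\bar u,\qquad
\bar u:=\sup_z\av{M_z}.
\end{equation}

Given $z$ and $Y$, consider a random walk $y_0=0,y_1,y_2,\dots$ whose increments
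have density $J$. After step $i\ge1$, it stops with probability
$\cos^2\vartheta(z+y_i,Y)$. Let $\tau$ be the total number of steps, and let
$\E_{z,Y}$ denote the expectation. The walk stops only where
$\dist(z+y_i,Y)>3\ell$. Since $\inf J>0$, the tail of $\tau$ decays
exponentially, uniformly in $z$ and $Y$. The mean change in potential energy of a
particle that follows the walk from $x$ is
\[
\Delta_z(x,Y)=\E_{z,Y}\,\varphi(x+y_\tau,Y)-\varphi(x,Y).
\]

\begin{proposition}[Relocation inequality]\label{prop:move}
For every $z\in\Lambda$ and $\theta\ge1$,
\begin{equation}\label{eq:move}
\begin{aligned}
(\ln\theta)\av{M_z}\le{}&
\Big\langle\sum_jg(x_j-z)^2\big(\beta\Delta_z(x_j,X_j)+C\,\E_{z,X_j}\tau\big)\Big\rangle\\
&+C\av{N_z}+C\theta\ell^3\av{(1+M_z)\varrho_z}.
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the operators.} For a path $\alpha=(y_1,\dots,y_n)$, put $y=y_n$
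and $\vartheta_i=\vartheta(z+y_i,Y)$. Define
\[
f_i(x,Y)=g(x-z)\prod_{l=1}^{i}\sin\vartheta_l,\qquad
m_\alpha(x,Y)=f_{n-1}(x,Y)\cos\vartheta_n ,
\]
and
\[
(O_\alpha\Psi)(X)=\sum_j(\pm1)^{j-1}\,m_\alpha(x_j-y,X_j)\,\Psi(x_j-y,X_j).
\]
The sign is that of the statistics, and the spin variables are carried along.
Thus $O_\alpha$ maps $\cH$ to itself.

The $j$-th term vanishes unless $x_j$ is the only particle in $B(z+y,2\ell)$. The
terms therefore have disjoint supports, and both their norms and their energies
add. In particular,
\[
O_\alpha^*O_\alpha=\sum_jm_\alpha(x_j,X_j)^2 .
\]
The moved particle ends at distance at least $\ell$ from the others, so
$O_\alpha$ preserves the form domain. Its translation does not change the kinetic
energy, because $A$ is constant.

Let $\Psi$ be an eigenfunction of $H-\sum_jv(x_j)$ with eigenvalue $E$, and let
$\cE_v$ be the form of this operator. By \eqref{eq:ims} and the remark following
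it,
\begin{equation}\label{eq:cost}
\cE_v(O_\alpha\Psi)-E\|O_\alpha\Psi\|^2
\le N\int\Big(|\nabla m_\alpha|^2
+m_\alpha^2\big[\varphi(x+y,Y)-\varphi(x,Y)+h_0T\big]\Big)|\Psi(x,Y)|^2 .
\end{equation}

The adjoint is
$(O_\alpha^*\Xi)(X)=\sum_j(\pm1)^{j-1}m_\alpha(x_j,X_j)\,\Xi(x_j+y,X_j)$. By the
Cauchy--Schwarz inequality,
\[
|O_\alpha^*\Xi|^2\le\sum_j\big(1+M_z(X_j)\big)\,\one\big(x_j\in B(z,2\ell)\big)\,
|\Xi(x_j+y,X_j)|^2 .
\]
Integrating and translating $x_j$, we find
\begin{equation}\label{eq:reverse}
O_\alpha O_\alpha^*\le(1+M_z)N_{z+y}.
\end{equation}

\emph{Step 2: the sum over paths.} Let $\int d\alpha$ denote the sum over $n\ge1$
of the integrals with respect to $\prod_{i\le n}J(y_i-y_{i-1})\,dy_i$. Then
$m_\alpha^2\,d\alpha$ is $g(x-z)^2$ times the law of the stopped walk.

To bound the gradients, we use the identity
\[
|\nabla m_\alpha|^2+|\nabla f_n|^2=|\nabla f_{n-1}|^2+f_{n-1}^2|\nabla\vartheta_n|^2
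\]
and the bound $|\nabla\vartheta_n|\le\pi/(2\ell)$. The sum over $n$ telescopes,
and we obtain
\begin{equation}\label{eq:fisher}
\int|\nabla m_\alpha|^2\,d\alpha\le\ell^{-2}\one\big(x\in B(z,2\ell)\big)
+C\ell^{-2}g(x-z)^2\,\E_{z,Y}\tau .
\end{equation}

Let $\varepsilon=1/(1+C_1)$. By \eqref{eq:J} we have
$\sum_{n\ge1}\varepsilon^nJ^{*n}\le J$, and hence
\begin{equation}\label{eq:damp}
\int\varepsilon^nN_{z+y_n}\,d\alpha\le\int J(y)N_{z+y}\,dy\le C\ell^3\varrho_z .
\end{equation}

We now apply Lemma \ref{lem:eeb} to $O_\alpha$, with $\theta\varepsilon^n$ in
place of $\theta$, and integrate over $\alpha$. The first term on the left
becomes
\[
(\ln\theta)\av{M_z}-\ln(1/\varepsilon)\Big\langle\sum_jg(x_j-z)^2\,\E_{z,X_j}\tau\Big\rangle .
\]
The second is controlled by \eqref{eq:reverse} and \eqref{eq:damp}. The right
side is controlled by \eqref{eq:cost}, \eqref{eq:fisher} and
$\beta\le4\ell^2$. Since $\tau\ge1$, the term with $h_0$ can be included in
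$C\,\E_{z,X_j}\tau$. This gives \eqref{eq:move}.
\end{proof}

\subsection{Coulomb gases}

\begin{proof}[Proof of Theorem \ref{thm:coulomb}]
We take $\ell=\lambda$ and
\[
r=\max\big\{\rho^{-1/3},(T/e^2\rho)^{1/2}\big\},\qquad b=\beta e^2r^2 .
\]
Then $\rho r^3\ge1$ and $b\rho\ge1$, with equality in at least one of the two,
and $r\le L$. By assumption $\rho\lambda^3$ is smaller than any universal
constant that we need. In particular, $r\ge10\lambda$.

\emph{Step 1: the energy of one step.} Let $J_0$ be the probability density on
$\R^3$ proportional to $(1+|x|/r)^{-6}$, and let $J$ be its periodization. It
satisfies \eqref{eq:J}. Moreover $J\le Cr^{-3}$ everywhere, and $J\ge cr^{-3}$ on
$B(0,3r)$. By Newton's theorem,
\[
w(x):=\frac1{|x|}-\Big(J_0*\frac1{|\cdot|}\Big)(x)
=\int_{|y|>|x|}\Big(\frac1{|x|}-\frac1{|y|}\Big)J_0(y)\,dy .
\]
Restricting the integral to $|y|>2|x|$ shows that
\[
w(x)\ge c|x|^{-1}(1+|x|/r)^{-3}\ge cr^2J_0(x).
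\]
We also have $\int w=\frac{2\pi}3\int|y|^2J_0(y)\,dy=Cr^2$. Comparing Fourier
coefficients, we see that $G-J*G$ is the periodization of $w$ minus its mean
value $Cr^2L^{-3}$.

We apply this to
$\varphi(x,Y)=e^2\sum_{x_i\in Y}G(x-x_i)-e^2(G*n_{\rm b})(x)$. Using
$N/L^3\le\rho$ and $0\le n_{\rm b}\le\rho$, we obtain
\begin{equation}\label{eq:newton}
\beta\big(J*\varphi(\cdot,Y)-\varphi(\cdot,Y)\big)(x)\le b\big(C\rho-c\varrho_x(Y)\big).
\end{equation}

\emph{Step 2: the energy of the whole walk.} Define
\[
\Theta_z(Y)=\E_{z,Y}\sum_{i=0}^{\tau-1}\varrho_{z+y_i}(Y)\ \ge\ \varrho_z(Y).
\]
The event $\{\tau>i\}$ is decided before step $i+1$ is made. We may therefore
write $\varphi(x+y_\tau,Y)-\varphi(x,Y)$ as a telescoping sum and apply
\eqref{eq:newton} to each term. The sum converges absolutely in expectation,
because $\varphi(\cdot,Y)$ is integrable, $J$ is bounded and $\E_{z,Y}\tau$ is
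finite. For $x\in B(z,2\lambda)$ with $x\notin Y$, we get from this and
\eqref{eq:J} that
\[
\beta\Delta_z(x,Y)\le Cb\rho\,\E_{z,Y}\tau-cb\,\Theta_z(Y).
\]
The walk continues after step $i+1$ only if that step ends within $4\lambda$ of
$Y$. Given $y_i$, this has probability at most $C\lambda^3\varrho_{z+y_i}(Y)$.
Hence
\[
\E_{z,Y}\tau\le1+C\lambda^3\Theta_z(Y).
\]
Since $b\rho\ge1$ and $\rho\lambda^3$ is small, the last two bounds combine to
give
\begin{equation}\label{eq:gain}
\beta\Delta_z(x,Y)+C\,\E_{z,Y}\tau\le Cb\rho-cb\,\varrho_z(Y).
\end{equation}

\emph{Step 3: the basic inequality.} Put
\[
\Pi(z)=\Big\langle\sum_jg(x_j-z)^2\varrho_z(X_j)\Big\rangle,\qquad
\bar n=\sup_z\av{N(B(z,r))}.
\]
The bounds on $J$ give
\[
\av{(1+M_z)\varrho_z}\le Cr^{-3}\bar n+\Pi(z)+Cr^{-3}\av{M_z}.
\]
We insert this and \eqref{eq:gain} into \eqref{eq:move}. Recall that
$b\ge1/\rho$ and $r^{-3}\le\rho$. If $\theta\rho\lambda^3$ is sufficiently small,
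the last two terms above can be absorbed, and we arrive at
\begin{equation}\label{eq:basic}
(\ln\theta-Cb\rho)\av{M_z}+cb\,\Pi(z)\le C\av{N_z}+C\theta\lambda^3r^{-3}\bar n .
\end{equation}

\emph{Step 4: the density on the scale $r$.} We take $\theta=1$ and integrate
\eqref{eq:basic} over $z\in B(z_0,2r)$. The integrals of $\av{M_z}$ and
$\av{N_z}$ are at most $C\lambda^3\bar n$. With $n=N(B(z_0,r))$, the integral of
$\Pi$ is at least $c\lambda^3r^{-3}\av{n(n-1)}$. It follows that
\begin{equation}\label{eq:second}
\av{n(n-1)}\le C\rho r^3\,\bar n .
\end{equation}
We use $\av{n^2}\ge\av n^2$ and take the supremum over $z_0$. This gives
\begin{equation}\label{eq:coarse}
\bar n\le C\rho r^3 .
\end{equation}

\emph{Step 5: the density on the scale $\rho^{-1/3}$.} We claim that, with a
universal $C_2\ge1$,
\begin{equation}\label{eq:goal}
\av{N(B(z,\rho^{-1/3}))}\le C_2\qquad\text{for all }z .
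\end{equation}
If $r=\rho^{-1/3}$, this is \eqref{eq:coarse}. Otherwise $b\rho=1$. In that case
\eqref{eq:basic}, \eqref{eq:cover} and \eqref{eq:coarse} yield
\[
(\ln\theta-C)\,\bar u\le C\theta\rho\lambda^3 .
\]
We choose $\theta$ to be the universal constant for which the bracket equals $1$.
This is allowed when $\rho\lambda^3$ is small enough. Then
$\bar u\le C\rho\lambda^3$, and \eqref{eq:goal} follows by covering
$B(z,\rho^{-1/3})$ with balls of radius $\lambda$.

Finally, let $R=C_2\lambda/c_0$. For small $\rho\lambda^3$ we have
$R\le\rho^{-1/3}$, so \eqref{eq:goal} implies \eqref{eq:criterion}. Theorem
\ref{thm:criterion} completes the proof.
\end{proof}

\subsection{Short-range forces}

Here we choose $J=L^{-3}$, so that $\varrho_z=\rho$. Each step stops the walk
with probability at least $1/2$. Thus $\E_{z,Y}\tau\le2$, and $y_\tau$ has a
density bounded by $2L^{-3}$. For $x\in B(z,2\ell)$ this implies
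\begin{equation}\label{eq:uniform}
\Delta_z(x,Y)\le2\rho\int_{|y|\ge\ell}V_+(y)\,dy-\varphi(x,Y).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:short}]
\emph{Cases 1 and 2.} Let $\ell=2\lambda/c_0$. Hard spheres with $a\ge\ell$ are
covered by the proof of Theorem \ref{thm:core}, so we may assume that $a<\ell$.
In both cases $\varphi\ge0$, and \eqref{eq:uniform} gives
$\beta\Delta_z\le2-\beta\varphi$. By \eqref{eq:move} and \eqref{eq:cover},
\begin{equation}\label{eq:rep}
(\ln\theta)\av{M_z}+\beta\Big\langle\sum_jg(x_j-z)^2\varphi(x_j,X_j)\Big\rangle
\le C\bar u+C\theta\rho\ell^3(1+\bar u).
\end{equation}
We drop the second term, take the supremum over $z$, and choose $\ln\theta=C+2$.
If $\rho\lambda^3$ is so small that $C\theta\rho\ell^3\le1$, we conclude that
$\bar u\le1$. Hence \eqref{eq:criterion} holds with $R=\ell$.

\emph{Case 3.} Constants may now depend on $s$ and $\kappa$. Let
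\[
\ell=\min\big\{(c_1/\rho)^{1/3},\,T^{-1/s}\big\}.
\]
Since $s>2$, the assumption $T\ge C(1+\rho^{2/3})$ with large $C$ makes both
$\ell$ and $\lambda/\ell$ as small as we wish. Moreover $T\ell^s\le1$.

Let $\psi$ be the periodization of $(1+|x|)^{-4}$. By \eqref{eq:LJ} and
\eqref{eq:uniform}, for $x_j\in B(z,2\ell)$ we have
\[
\ell^s\Delta_z(x_j,X_j)\le C-c(N_z-1)+C\ell^s\sum_i\psi(x_i-z).
\]
The last sum is at most $C\ell^{-3}\int\psi(z'-z)N_{z'}\,dz'$. Put
$\bar m=\sup_z\av{N_z^2}$. We multiply \eqref{eq:move}, with $\theta=1$, by
$T\ell^s$ and use the Cauchy--Schwarz inequality. This gives
\[
\av{M_zN_z}\le C\big(1+\sqrt{\bar m}\big)+C\ell^{s-3}\,\bar m .
\]
Now $N(B(z,\ell))^2\le M_zN_z$, so a covering argument shows that
$\bar m\le C\sup_z\av{M_zN_z}$. The number $\bar m$ is finite and $\ell^{s-3}$ is
small. Therefore
\begin{equation}\label{eq:LJsecond}
\bar m\le C .
\end{equation}
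In particular, $\av{N(B(z,\ell))}\le C_3$ for some $C_3\ge1$. Once $\lambda/\ell$
is small enough, \eqref{eq:criterion} holds with $R=C_3\lambda/c_0\le\ell$.
\end{proof}

\subsection{The one-particle density matrix}

It remains to pass from bounded operators to $\gamma$.

\begin{proof}[Proof of Corollary \ref{cor:bec}]
We first check that $m_2=\max_z\omega(N(Q_z)^2)$ is bounded independently of $N$
and $L$.

With a hard core, $N(Q_z)$ is itself bounded. For Coulomb gases the claim follows
from \eqref{eq:second} and \eqref{eq:coarse}, and for potentials of Lennard-Jones
type from \eqref{eq:LJsecond}. In case 2 of Theorem \ref{thm:short}, we use
\eqref{eq:rep} with $\theta=1$ and $\bar u\le1$. It bounds the expected number of
pairs in any ball near $z$ on which $V$, evaluated at differences, is bounded
away from zero. A bounded number of such balls cover $Q_z$.

Let $f$ and $f'$ be normalized, have definite spins, and be supported in $Q_z$
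and $Q_{z'}$. Put $O=a^*(f)a(f')$ and $\mathcal N=N(Q_z\cup Q_{z'})$. Then $O$
commutes with $\mathcal N$, and
$|\langle\Psi,O\Psi\rangle|\le\langle\Psi,\mathcal N\Psi\rangle$ for all $\Psi$.
This already proves the claim for $|z-z'|\le2\lambda$.

Otherwise, let $D=|z-z'|-\lambda$. The operator $O\one(\mathcal N\le n)$ has norm
at most $n$ and carries charge over distance $D$. By \eqref{eq:decay},
\[
|\omega(O)|\le Kn\,e^{-D/\lambda}+\omega\big(\mathcal N\one(\mathcal N>n)\big)
\le Kn\,e^{-D/\lambda}+\frac{4m_2}{n}.
\]
The choice $n=e^{D/(2\lambda)}$ gives the stated decay. The bound on $\|\gamma\|$
then follows from the Schur test.
\end{proof}

\end{document}
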